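\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper, total={5.76in, 8.5in}]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}

\title[Noncompact ancient solutions of Ricci flow]{Noncompact ancient solutions of Ricci flow and steady solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lynch and Royo Abrego proved that a simply connected, $\kappa$-noncollapsed Type~I ancient Ricci flow with nonnegative sectional curvature is the product of a Euclidean space and a compact solution. We study what happens without the Type~I assumption. Suppose a weakly PIC2 ancient $\kappa$-solution has asymptotic shrinker $\R^k\times N$, with $N$ compact and locally irreducible, as is the case for every round cylinder. We show that it is the product of a Euclidean space with either a compact solution or a steady gradient soliton. For simply connected solutions of dimension four, no assumption on the shrinker is needed. We also remove the noncollapsing assumption from the Type~I theorem.
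\end{abstract}

\maketitle

\section{Introduction}

Blowing up a singularity of the Ricci flow produces a solution which is defined for all sufficiently negative times. Among such ancient solutions, the known noncompact examples which are nonnegatively curved and noncollapsed are all assembled from Euclidean spaces, compact solutions and steady solitons. There are no others in dimension 3 \cite{Brendle_20}, or among uniformly PIC solutions in higher dimensions \cite{Brendle-Naff}. In both settings the relevant model at $t=-\infty$ is a cylinder with a single axial direction. In this paper we allow any number of axial directions.

By an ancient $\kappa$-solution we mean a connected, complete, nonflat Ricci flow $(M^n,g(t))$, $t\in(-\infty,0]$, which has bounded curvature and is $\kappa$-noncollapsed.\footnote{A ball of radius $r$ on which $|\Rm|\le r^{-2}$ has volume at least $\kappa r^n$.} An ancient solution is Type~I if $|t||\Rm|$ is bounded. It is weakly PIC2 if its product with $\R^2$ has nonnegative isotropic curvature. This follows from nonnegativity of the curvature operator, and implies nonnegativity of the sectional curvature. Every weakly PIC2 ancient $\kappa$-solution has an asymptotic shrinker at $t=-\infty$ (see Lemma~\ref{facts}).

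Lynch and Royo Abrego \cite[Theorem~1.1]{LRA} showed that a simply connected, noncompact Type~I ancient $\kappa$-solution with nonnegative sectional curvature is the product of $\R^m$ with a compact solution. They also pointed out that the known noncompact Type~II examples are steady solitons. Our main result accounts for this. It makes no assumption on the growth of the curvature.

\begin{theorem}\label{main}
Let $(M,g(t))$ be a weakly PIC2 ancient $\kappa$-solution. Suppose it has an asymptotic shrinker isometric to $\R^k\times N$, where $N$ is compact and has irreducible universal cover. Then $(M,g(t))$ is isometric to $\R^m\times(M',g'(t))$ for some $m\ge0$, where either $M'$ is compact or $(M',g'(t))$ is a steady gradient soliton.
\end{theorem}

The hypothesis holds for all of the cylinders $\R^k\times(\Sph^{n-k}/\Gamma)$. In dimension 4 it can be dropped.

\begin{theorem}\label{four}
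A simply connected, noncompact, weakly PIC2 ancient $\kappa$-solution of dimension 4 is either a steady gradient soliton, or the product of a Euclidean space with a compact solution.
\end{theorem}

On a steady soliton, $\sup_M R$ does not depend on time. For the solutions above, the Type~I bound can therefore be replaced by the weakest possible decay assumption. The Bryant soliton shows that some decay is necessary.

\begin{corollary}\label{decay}
Let $(M,g(t))$ be as in Theorem~\ref{main} or Theorem~\ref{four}. If
\[\liminf_{t\to-\infty}\,\sup_M R=0,\]
then $(M,g(t))$ is the product of a Euclidean space with a compact solution.
\end{corollary}

Four-dimensional $\kappa$-noncollapsed steady solitons with nonnegative sectional curvature are classified in a recent preprint of Deng \cite{Deng}, which builds on work of Fang \cite{Fang}. Combine this with Theorem~\ref{four} and the classification in lower dimensions \cite{Perelman, Brendle_20, BDS}. Up to scaling and time translation, a solution as in Theorem~\ref{four} is then one of the following:
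\begin{itemize}
\item A shrinking cylinder $\R\times\Sph^3$ or $\R^2\times\Sph^2$.
\item The product of $\R$ with Perelman's ancient oval on $\Sph^3$, or with the three-dimensional Bryant soliton.
\item The four-dimensional Bryant soliton, or one of Lai's solitons \cite{Lai}.
\end{itemize}
For simply connected solutions, this is the noncompact part of Haslhofer's conjecture \cite[Conjecture~1.3]{Haslhofer}. We use \cite{Deng} only to obtain this list.

Our last result strengthens \cite[Theorem~1.1]{LRA} in its original generality, by removing the noncollapsing assumption. It is much easier than Theorem~\ref{main}, and is obtained by combining that theorem of Lynch and Royo Abrego with work of Ni \cite{Ni} and Cheng--Zhang \cite{Cheng-Zhang}.

\begin{theorem}\label{collapsed}
Let $(M,g(t))$ be a complete, simply connected, noncompact, nonflat Type~I ancient solution with bounded nonnegative sectional curvature. Then $(M,g(t))$ is the product of $\R^m$ with a compact solution, where $1\le m\le n-2$.
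\end{theorem}

We expect that every simply connected, weakly PIC2 ancient $\kappa$-solution is a product of Euclidean, compact and steady factors. We do not prove this for $n\geq5$. Two kinds of asymptotic shrinker remain untreated: those whose compact factor is reducible, and quotients by a group which acts nontrivially on the Euclidean factor.

\subsection{Further related work}
For solutions with nonnegative curvature operator and asymptotic shrinker $\R\times\Sph^{n-1}$, Theorem~\ref{main} follows from work of Hebbar \cite{Hebbar} and Brendle--Naff \cite{Brendle-Naff}. For $\R^k\times\Sph^{n-k}$, the closest result is due to Bamler and Lai \cite{Bamler-Lai}. They show that the leading deviation from the cylinder is linear or quadratic in the axial variables, and that in the linear case a $\kappa$-solution is the product of $\R^{k-1}$ with a Bryant soliton. The classification in the quadratic case is left open there. Theorem~\ref{main} covers both cases, and its proof uses no expansion of the metric. For the corresponding results on mean curvature flow, see \cite{Brendle-Choi, Bamler-Lai_MCF}. Under the assumption of positive sectional curvature, the noncollapsing needed for Theorem~\ref{collapsed} was proved in \cite{Cheng-Zhang}.

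Several of our tools come from earlier work. Brendle used the Ricci tensor as a barrier for the Lichnerowicz heat equation in \cite{Brendle_20}. Ni deformed Busemann functions by the heat equation along the Ricci flow in \cite{Ni}. The blow-down argument in Section~\ref{liouville section} is modelled on Simon's scaling method \cite{Simon}, and we produce a line by the Toponogov argument in \cite[Lemma~2.3]{LRA}.

\subsection{Outline}
The Ricci tensor solves the Lichnerowicz heat equation, and so does the Hessian of any solution of the heat equation. The plan is to find an ancient convex solution $u$ of the heat equation, and to show that $\nabla^2u$ is a multiple of $\Ric$.

The main difficulty is to control the regions of high curvature, which are not seen by the asymptotic shrinker. This is done in Section~\ref{barrier section} by means of a global barrier. In Section~\ref{liouville section} we use the barrier to prove that a nonnegative, decaying solution of the Lichnerowicz heat equation is a multiple of $\Ric$. In Section~\ref{convex section} we construct $u$ and prove Theorems~\ref{main} and~\ref{four}. Section~\ref{type I section} contains the proof of Theorem~\ref{collapsed}.

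\section{A barrier for the Lichnerowicz heat equation}\label{barrier section}

In Sections~\ref{barrier section}--\ref{convex section}, $(M,g(t))$ is a weakly PIC2 ancient $\kappa$-solution and $\tau=-t$. The letters $c$ and $C$ denote positive constants which may depend on the solution.

We identify symmetric two-tensors with endomorphisms, and write $D_t$ for the time derivative in Uhlenbeck's frame, so that $D_tg=0$. Set
\[\Box=D_t-\Delta,\qquad (\cR h)_{ij}=2\Rm_{ikjl}h_{kl},\qquad \cD=\Box-\cR.\]
The Lichnerowicz heat equation is $\cD h=0$. It is solved by $\Ric$, and by $\nabla^2u$ whenever $\Box u=0$. We have $\cR g=2\Ric$. Since the sectional curvature is nonnegative, $h\ge0$ implies $\cR h\ge0$. Moreover, if $v$ is a unit vector and $\{e_i\}$ diagonalises $\Ric$, then $\Ric(e_i,e_i)\ge\Rm(v,e_i,v,e_i)\geq 0$, and so
\begin{equation}\label{reaction}
(\cR\Ric)(v,v)\ge2\sum_i\Rm(v,e_i,v,e_i)^2\ge\frac2n\Ric(v,v)^2.
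\end{equation}

Fix $p\in M$. Let $\ell(x,\tau)$ be Perelman's reduced distance from $(p,0)$, and put $\bar L=4\tau\ell$. The next lemma collects known facts. Parts (a)--(c) go back to \cite[Sections~7 and~11]{Perelman}, with details in \cite{Ye} and \cite[Chapter~9]{Morgan-Tian}. They extend to weakly PIC2 solutions by Brendle's Harnack inequality \cite{Brendle_Harnack}; see \cite[Section~6]{Brendle_surgery}. The structure of the shrinker in (c) is from \cite{Munteanu-Wang, Li-Ni}; see also \cite[Section~2]{Li}. Part (d) is from \cite{Kotschwar}.

\begin{lemma}\label{facts}
\begin{enumerate}[(a)]
\item We have $R>0$, $\partial_tR\ge0$ and $|\nabla^i\Rm|\le C_iR^{1+i/2}$. In particular, $|\nabla R^{-1/2}|+|\partial_tR^{-1}|\le C$. The inequality $\partial_tR\geq0$ does not require noncollapsing.
\item We have $\bar L\ge d_0(p,\cdot)^2$, with equality in the limit $\tau\to0$, and
\[|\nabla\ell|^2+R+|\partial_\tau\ell|\le C_0\frac\ell\tau,\qquad \Box\ell\ge\frac{\ell-n/2}{\tau},\]
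the latter in the barrier sense. There are points $z_\tau$ with $\ell(z_\tau,\tau)\le n/2$, and $1+\ell$ is uniformly comparable to $1+\tau^{-1}d_{-\tau}(z_\tau,\cdot)^2$.
\item If $\tau_j\to\infty$, the flows $g_j(t)=\tau_j^{-1}g(\tau_jt)$, based at $z_{\tau_j}$, subconverge smoothly for $t<0$ to a nonflat gradient shrinking soliton $(\bar M,\bar g(t))$, called an asymptotic shrinker. It has the form $(\R^k\times\tilde N)/\Gamma$. Here $\tilde N$ is a simply connected compact symmetric space with $\Ric=\bar g/2\tau$, and $\Gamma$ is a finite group acting linearly on the first factor. The reduced distances converge locally uniformly to $\bar\ell=|y|^2/4\tau+\mathrm{const}$, where $y\in\R^k$.
\item The de Rham decomposition of the universal cover of a complete Ricci flow with bounded curvature does not depend on time.
\end{enumerate}
\end{lemma}

The cover $\R^k\times\tilde N$ is the same for all asymptotic shrinkers of a given solution. Indeed, there are finitely many possibilities, each determined by its curvature tensor at a point. By self-similarity, sequences of scales with bounded ratio give the same one. So the possibility which is closest at scale $\tau$ is eventually constant.

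For $s\le t$, let $P_{s,t}$ be the solution operator of $\Box Z=0$ on bounded tensors. On functions it is given by integration against a probability measure $\nu_{x,t;s}$. We record two consequences of (b). Since $\bar L+2nt$ is a supersolution of the heat equation,
\begin{equation}\label{moment}
\int\bar L(\cdot,\tau)\,d\nu_{x,-\tau';-\tau}\le\bar L(x,\tau')+2n(\tau-\tau')\qquad\text{for }0\le\tau'<\tau.
\end{equation}
Next, $d_{-\tau'}(z_\tau,z_{\tau'})\le C\sqrt\tau$ for $\tau'\in[\tau/2,\tau]$. Distances do not increase with $t$, so summing a geometric series gives the same bound for all $\tau'\le\tau$. Hence
\begin{equation}\label{static}
\bar L(x,\tau')\le C\big(\bar L(x,\tau)+\tau\big)\qquad\text{for }0\le\tau'\le\tau.
\end{equation}

The aim of this section is the following result.

\begin{proposition}\label{barrier}
There exist $\theta\in(0,1/4)$ and a continuous symmetric two-tensor $\Phi$ on $M\times(-\infty,0)$ such that $ce^{\theta\ell}g\le\Phi\le Ce^{\theta\ell}g$ and, in the barrier sense,
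\[\cD\Phi\ge\frac{c\ell-C}{\tau}\,\Phi.\]
\end{proposition}

We obtain $\Phi$ by perturbing a multiple of $e^{\theta\ell}\Ric$. The main term in the perturbation is
\[F_\lambda(t)=\int_{-\infty}^te^{-\lambda(t-s)}P_{s,t}\Ric(s)\,ds,\qquad\lambda>0.\]
Since $\Box\Ric\ge0$, we have $0\le P_{s,t}\Ric(s)\le\Ric(t)$. Thus
\begin{equation}\label{F}
\Box F_\lambda=\Ric-\lambda F_\lambda,\qquad0\le F_\lambda\le\lambda^{-1}\Ric.
\end{equation}
The key point is that, as $\lambda\to0$, noncollapsing forces $F_\lambda$ to diverge in every curved direction. To prove this we need the following observation.

\begin{lemma}\label{factor}
If $(M,g(t))=M_1\times M_2$ and $M_1$ is nonflat, then $M_1$ is a weakly PIC2 ancient $\kappa'$-solution for some $\kappa'>0$.
\end{lemma}

\begin{proof}
Only noncollapsing needs to be checked. Suppose $|\Rm|\le r^{-2}$ on $B_t(x_1,r)\subset M_1$. By the Harnack inequality on $M_1$, the curvature on this set is at most $Cr^{-2}$ at all earlier times. The maximum principle for the scalar curvature of $M_2$ gives a point $x_2$ where it is at most $nr^{-2}$ at time $t-r^2$. By Lemma~\ref{facts}(a), at that time the curvature of $M$ is at most $Cr^{-2}$ on the ball of radius $cr$ about $(x_1,x_2)$. Noncollapsing of $M$ and Bishop's inequality on $M_2$ now give $\vol B_{t-r^2}(x_1,cr)\ge cr^{\dim M_1}$. This ball lies in $B_t(x_1,r)$, where the metrics at times $t-r^2$ and $t$ are uniformly equivalent.
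\end{proof}

\begin{lemma}\label{divergence}
If $\Ric(v,v)>0$ at $(x,0)$, then $F_\lambda(v,v)\to\infty$ as $\lambda\to0$.
\end{lemma}

\begin{proof}
The tensor $F_\lambda$ lifts to the universal cover, and respects its de Rham decomposition. By Lemmas~\ref{facts}(d) and~\ref{factor}, we may assume that $(M,g(t))$ is irreducible at all times.

For any $(x',t)$ and $s>0$, Lemma~\ref{facts}(a) gives
\begin{equation}\label{R lower}
R(\cdot,t-s)^{-1}\le C\big(R(x',t)^{-1}+d_t(x',\cdot)^2+s\big).
\end{equation}
By \eqref{moment} with base point $(x',t)$, we have $\int d_t(x',\cdot)^2\,d\nu_{x',t;t-s}\le2ns$. Jensen's inequality then yields
\[\tr F_\lambda(x',t)\ge c\int_0^\infty\frac{e^{-\lambda s}}{R(x',t)^{-1}+s}\,ds.\]
So $\tr F_\lambda$ increases to infinity at every point as $\lambda\to0$.

For $t<0$, write $(P_{t,0}Z)(v,v)=\int_M\langle\Xi(t),Z\rangle\,d\vol_{g(t)}$. The kernel $\Xi$ is a nonzero, nonnegative symmetric two-tensor which solves $(-D_t-\Delta+R)\Xi=0$. By Hamilton's strong maximum principle \cite[Section~8]{Hamilton}, applied in reversed time, its null space is a parallel subbundle at some time $t_1<0$. By irreducibility, $\Xi(t_1)>0$. Hence, for any fixed ball $B$,
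\[F_\lambda(v,v)\ge e^{\lambda t_1}\big(P_{t_1,0}F_\lambda(t_1)\big)(v,v)\ge c\,e^{\lambda t_1}\int_B\tr F_\lambda(t_1)\,d\vol_{g(t_1)},\]
and the right-hand side tends to infinity.
\end{proof}

For $\Lambda\ge n$ define $\rho=(\ell+\Lambda)/\tau$. Then $R+|\nabla\ell|^2\le C_0\rho$. If we rescale parabolically so that $\rho=1$ at a given point, then $\tau\ge\Lambda$ at that point.

\begin{lemma}\label{uniform}
For each $A>0$ there exist $\sigma$ and $\Lambda_0$ such that, if $\Lambda\ge\Lambda_0$, then at every point of $M\times(-\infty,0)$,
\[F_{\rho/\sigma}\ge A\rho^{-1}\Ric-\tfrac1{16}g.\]
\end{lemma}

\begin{proof}
If not, the inequality fails on unit vectors $v_j$ at points $(x_j,t_j)$, for parameters $\sigma_j,\Lambda_j\to\infty$. Rescale so that $\rho(x_j,t_j)=1$. Then
\[\Ric(v_j,v_j)>\frac1{16A},\qquad F_{1/\sigma_j}(v_j,v_j)\le AC_0.\]
We have $|\nabla\sqrt\rho|\le C/\tau\le C/\Lambda_j$ at time $t_j$. So $R\le C_0+o(1)$ on balls about $x_j$ of any fixed radius, at time $t_j$ and hence at all earlier times. A subsequence of the flows, shifted in time and based at $(x_j,t_j)$, therefore converges to a weakly PIC2 ancient $\kappa$-solution. In particular the limit has bounded curvature. It carries a unit vector $v$ with $\Ric(v,v)>0$.

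For fixed $\lambda$, the tensors $F_\lambda$ subconverge to a bounded ancient solution of the equation in \eqref{F}. By the maximum principle, this is the tensor $F_\lambda$ of the limit. As $F_\lambda$ is nonincreasing in $\lambda$, we obtain $F_\lambda(v,v)\le AC_0$ for every $\lambda>0$. This contradicts Lemma~\ref{divergence}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{barrier}]
For a parameter $r>0$, set
\[H_r=r^{-1}\Ric+\theta\Big(\tfrac1{16}g+br^{-1}Rg-\tfrac14F_{r/\sigma}\Big),\]
and define $\Phi=e^{\theta\ell}H_\rho$. The constants will be chosen in the order $b$, $\sigma$, $\theta$, $\Lambda$. The assertions are scale-invariant, so we work at a point where $\rho=1$. There $R+|\nabla\ell|^2\le C_0$ and $\tau\ge\Lambda$. Write $H=H_1$. Derivatives of $H$ are taken with $r$ fixed, and primes denote derivatives in $r$. Let $v$ be a unit vector and put $\xi=\Ric(v,v)$.

\emph{Step 1. Bounds for $H$.} We require $\theta\sigma\le1/4$. Then \eqref{F} gives
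\begin{equation}\label{H bounds}
\tfrac{15}{16}\Ric+\tfrac\theta{16}g\le H\le Cg,
\end{equation}
which proves the stated bounds for $\Phi$.

On a backward parabolic ball of radius $cR^{-1/2}$, the curvature is at most $CR$. There the tensors $P_{s,t}\Ric(s)$ are bounded by $CR$, and their initial data have gradient at most $CR^{3/2}$. Local derivative estimates give $|\nabla P_{s,t}\Ric(s)|\le CR^{3/2}$, uniformly in $s$. It follows that $H'$, $H''$ and $\nabla H'$ are bounded independently of $\Lambda$, and that $|\nabla F_{1/\sigma}|\le C\sigma R$.

Extend $v$ by parallel transport along a geodesic through our point. Up to distance $cR^{-1/2}$, the function $\Ric(v,v)$ is nonnegative and has second derivative at most $CR^2$. Taylor's formula at distance $c\sqrt\xi/R$ gives $|(\nabla\Ric)(v,v)|\le CR\sqrt\xi$. Consequently
\begin{equation}\label{H gradient}
2|(\nabla_{\nabla\ell}H)(v,v)|\le C_1R\sqrt\xi+C_2\theta R.
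\end{equation}
Here $C_1$ is independent of all four constants, while $C_2$ depends on $b$ and $\sigma$ but not on $\theta$ or $\Lambda$. We fix $b=n(C_1^2+1)$, and take $\sigma$ and $\Lambda_0$ from Lemma~\ref{uniform} with $A=2bn^2$.

\emph{Step 2. The evolution of $H$.} Using $\cD\Ric=0$, $\cD g=-2\Ric$ and \eqref{F}, we compute
\[\theta^{-1}\cD H=-\tfrac38\Ric+2b\big(|\Ric|^2g-R\Ric\big)+\tfrac1{4\sigma}F_{1/\sigma}+\tfrac14\cR F_{1/\sigma}.\]
Lemma~\ref{uniform} and \eqref{reaction} imply $(\cR F_{1/\sigma})(v,v)\ge4bn\xi^2-\xi/8$. Also $|\Ric|^2\ge R^2/n$ and $2R\xi\le R^2/n+n\xi^2$. Therefore
\begin{equation}\label{H evolution}
\theta^{-1}(\cD H)(v,v)\ge-\tfrac12\xi+(C_1^2+1)R^2.
\end{equation}
Suppose $\theta C_0\le1/8$. By \eqref{H bounds}, $(1-\theta C_0)H(v,v)\ge\frac34\xi+\frac\theta{20}$. Combining this with \eqref{H gradient} and \eqref{H evolution}, we obtain
\begin{align*}
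\big[(1-\theta C_0)H&+\theta^{-1}\cD H-2\nabla_{\nabla\ell}H\big](v,v)\\
&\ge\tfrac\theta{20}+\big(\tfrac14\xi-C_1R\sqrt\xi+C_1^2R^2\big)+\big(R^2-C_2\theta R\big)\\
&\ge\tfrac\theta{20}-\tfrac14C_2^2\theta^2.
\end{align*}
We fix $\theta\in(0,1/4)$ so small that the last expression is at least $\theta/40$.

\emph{Step 3. The evolution of $\Phi$.} Where $\ell$ is smooth, the chain rule gives
\begin{align*}
e^{-\theta\ell}\cD\Phi={}&\theta\big(\Box\ell-\theta|\nabla\ell|^2\big)H+\cD H-2\theta\nabla_{\nabla\ell}H\\
&+H'\,\Box\rho-H''|\nabla\rho|^2-2\nabla_{\nabla\rho}H'-2\theta\langle\nabla\ell,\nabla\rho\rangle H',
\end{align*}
with $\nabla\rho=\nabla\ell/\tau$ and $\Box\rho=(\Box\ell+1)/\tau$. The coefficient of $\Box\ell$ is $\theta H+H'/\tau$, which is positive definite if $\Lambda$ is large. So we may replace $\Box\ell$ by its lower bound
\[\frac{\ell-n/2}\tau=1-\frac{\Lambda+n/2}\tau\in[-1,1].\]
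The second line is then bounded by $C/\Lambda$. For $\Lambda$ sufficiently large, Step~2 gives
\[\cD\Phi+\frac{\theta(\Lambda+n/2)}\tau\,\Phi\ge\Big(\frac{\theta^2}{40}-\frac C\Lambda\Big)e^{\theta\ell}g\ge c\rho\,\Phi.\]
Since $\rho\ge\ell/\tau$, this is the desired inequality.

Finally, positivity of $\theta H+H'/\tau$ means that $\Phi$ depends monotonically on the value of $\ell$. Replacing $\ell$ by a smooth upper barrier thus produces a smooth upper barrier for $\Phi$, and the same computation applies to it.
\end{proof}

\section{Nonnegative solutions are multiples of the Ricci tensor}\label{liouville section}

In this section a \emph{solution} is a symmetric two-tensor $h$ on $M\times(-\infty,0)$ such that $\cD h=0$, and such that $|h|\le C(1+\ell)^C$ on each compact time interval, for some $C$ depending on the interval. With $\theta$ as in Proposition~\ref{barrier}, define
\[\|h\|_\tau=\sup_M\,e^{-\theta\ell(\cdot,\tau)}|h(\cdot,-\tau)|.\]
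This is continuous in $\tau$. By Lemma~\ref{facts}(b) and \eqref{R lower},
\begin{equation}\label{Ric norm}
c\tau^{-1}\le\|\Ric\|_\tau\le C\tau^{-1}\qquad\text{for }\tau\ge1.
\end{equation}
We will prove the following Liouville theorem.

\begin{proposition}\label{liouville}
Suppose the factor $\tilde N$ in Lemma~\ref{facts}(c) is irreducible. If $h\ge0$ is a solution and $\|h\|_\tau\le C\tau^{-\beta_0}$ for $\tau\ge1$ and some $\beta_0>0$, then $h$ is a constant multiple of $\Ric$.
\end{proposition}

The barrier enters through the next lemma. We use the same notation on the rescaled flows $g_j$ of Lemma~\ref{facts}(c). Proposition~\ref{barrier} holds on them with unchanged constants.

\begin{lemma}\label{tight}
\begin{enumerate}[(i)]
\item There is a constant $q$ such that every solution satisfies $\|h\|_{\tau'}\le C(\tau/\tau')^q\|h\|_\tau$ for $\tau'\le\tau$.
\item Suppose $g_j$ converges to an asymptotic shrinker, and let $h_j$ be solutions on $(M,g_j)$. If $\|h_j\|_2$ is bounded and $h_j\to0$ locally uniformly, then $\|h_j\|_\tau\to0$ for each $\tau\in(0,2)$.
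\end{enumerate}
\end{lemma}

\begin{proof}
Since $\cR$ preserves nonnegativity, the tensor maximum principle applies to $\cD$. There is no contribution from spatial infinity, because $e^{-\theta\ell}|h|\to0$ there. For large $q$, the tensor $\tau^{-q}\Phi$ is a strict supersolution. Comparing $\pm h$ with its multiples gives (i).

For (ii), fix $\mu,\varepsilon>0$ and $\tau_0\in(0,2)$. Choose $K$ so that $\cD\Phi\ge2\mu\Phi/\tau$ on $\{\ell\ge K\}$. On this set, $(\varepsilon+C'(\tau/2)^\mu)\Phi$ is a strict supersolution. We take $C'$, depending only on $\sup_j\|h_j\|_2$, so that it dominates $\pm h_j$ at $\tau=2$. By Lemma~\ref{facts}(b), the sets $\{\ell\le K,\ \tau_0\le\tau\le2\}$ correspond to a bounded region of the limit. So $\pm h_j<\varepsilon\Phi$ on them when $j$ is large. The maximum principle gives
\[\limsup_{j\to\infty}\|h_j\|_{\tau_0}\le C\big(\varepsilon+C'(\tau_0/2)^\mu\big).\]
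Now let $\varepsilon\to0$ and $\mu\to\infty$.
\end{proof}

Next we treat the asymptotic shrinker itself. This is the only place where irreducibility of $\tilde N$ is used.

\begin{lemma}\label{model}
Suppose $\tilde N$ is irreducible. There is a number $\gamma\in(0,1)$ with the following property. Let $\cD\bar h=0$ on an asymptotic shrinker, with $\|\bar h\|_\tau$ locally bounded and $\|\bar h\|_\tau\le C\tau^{-\beta}$ for $\tau\ge1$. If $\beta>\gamma$, or if $\beta>0$ and $\bar h\ge0$, then $\bar h$ is a constant multiple of $\Ric$.
\end{lemma}

\begin{proof}
We lift to $\R^k\times\tilde N$. In the variables $y/\sqrt\tau$ and $s=-\log\tau$, the equation becomes $\partial_s\bar h=\mathcal L\bar h$, where
\[\mathcal L=\Delta-\tfrac12y\cdot\nabla+\cR\]
is taken at $\tau=1$. This operator is self-adjoint with respect to the weight $e^{-|y|^2/4}$. It has discrete spectrum, and a basis of eigentensors which are polynomial in $y$. If $\psi$ is a symmetric two-tensor with eigenvalues $\psi_i$ and eigenvectors $e_i$, then
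\[\langle\cR\psi,\psi\rangle=2\sum_{i,j}\Rm_{ijij}\psi_i\psi_j\le2\sum_i\Ric_{ii}\psi_i^2=\langle g_{\tilde N},\psi^2\rangle\le|\psi|^2.\]
So the eigenvalues of $\mathcal L$ are at most 1. An eigentensor with eigenvalue 1 is parallel and vanishes on $\R^k$. By irreducibility it is a multiple of $g_{\tilde N}=2\Ric$. Choose $\gamma\in(0,1)$ so that there are no eigenvalues in $(\gamma,1)$.

Since $\theta<1/4$, we may expand $\bar h$ in eigentensors. The component with eigenvalue $\lambda$ is proportional to $\tau^{-\lambda}$. Letting $\tau\to\infty$, we see that only the finitely many eigenvalues in $[\beta,1]$ occur. This settles the case $\beta>\gamma$.

Suppose instead that $\beta>0$, $\bar h\ge0$ and $\bar h\neq0$. Let $\lambda$ be the least eigenvalue which occurs. Its component $\psi$ is the limit of $\tau^\lambda\bar h$ as $\tau\to\infty$, so $\psi\ge0$. If $\lambda<1$, then $\psi$ is orthogonal to $g_{\tilde N}$, and being nonnegative it must vanish on $T\tilde N$. But then $\cR\psi=0$, so $\lambda\le0$. This contradicts $\lambda\geq\beta$.
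\end{proof}

\begin{proof}[Proof of Proposition~\ref{liouville}]
We use the following blow-down argument twice. Let $s_j\to\infty$, and let $\Ric_j$ be the Ricci tensor of $g_j(t)=s_j^{-1}g(s_jt)$. Let $h_j$ be solutions on $(M,g_j)$ with $\|h_j\|_\tau\le C\tau^{-\beta}$ for $\tau\ge1$. By Lemma~\ref{tight}(i) and interior estimates, a subsequence converges smoothly on an asymptotic shrinker, for all $t<0$. If Lemma~\ref{model} applies, the limit is $a\Ric$ for some constant $a$. Then Lemma~\ref{tight}(ii) gives
\begin{equation}\label{blowdown}
\|h_j-a\Ric_j\|_\tau\to0\qquad\text{for }\tau\in(0,2).
\end{equation}
Also, since $R\le C_0\ell/\tau$, the numbers $\tau\|\Ric_j\|_\tau$ converge to a positive limit which does not depend on $\tau$.

\emph{Step 1.} We claim that $\|h\|_\tau=O(\tau^{-1+\delta})$ for every $\delta>0$. Fix $0<\beta<\min\{\beta_0,1\}$ and set $\Theta(\tau)=\max_{s\ge\tau}s^\beta\|h\|_s$. By Lemma~\ref{tight}(i), we may assume $\Theta$ never vanishes. Given $\tau_j\to\infty$, choose $s_j\ge2\tau_j$ at which the maximum defining $\Theta(2\tau_j)$ is attained. The solutions $h_j(t)=h(s_jt)/\|h\|_{s_j}$ are nonnegative, and satisfy $\|h_j\|_1=1$ and $\|h_j\|_\tau\le\tau^{-\beta}$ for $\tau\ge1$. By \eqref{blowdown}, $\|h_j\|_{1/2}\to2$ along a subsequence. Hence
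\[\Theta(\tau_j)\ge(s_j/2)^\beta\|h\|_{s_j/2}=\big(2^{1-\beta}+o(1)\big)\Theta(2\tau_j).\]
The sequence $\tau_j$ was arbitrary, so $\liminf_{\tau\to\infty}\Theta(\tau)/\Theta(2\tau)\ge2^{1-\beta}$. The claim follows by iteration.

\emph{Step 2.} Now fix $\beta\in(\gamma,1)$. Define
\[e(s)=\min_{a\in\R}\|h-a\Ric\|_s,\]
and let $a(s)$ attain the minimum. By Step~1, $s^\beta e(s)\to0$. Suppose $e(s)>0$ for arbitrarily large $s$. Then we can find $s_j\to\infty$ such that $e(s_j)>0$ and
\[e(s)\le2(s/s_j)^{-\beta}e(s_j)\qquad\text{for }s\ge s_j.\]
For $s'\in[s/2,s]$, Lemma~\ref{tight}(i) gives $e(s')\le\|h-a(s)\Ric\|_{s'}\le Ce(s)$. In view of \eqref{Ric norm}, this implies $|a(s)-a(s')|\le Cse(s)$. Summing over dyadic scales and using $\beta<1$, we get $|a(s)-a(s_j)|\le Cs(s/s_j)^{-\beta}e(s_j)$ for $s\geq s_j$. So the solutions
\[h_j(t)=e(s_j)^{-1}\big(h-a(s_j)\Ric\big)(s_jt)\]
satisfy $\|h_j\|_\tau\le C\tau^{-\beta}$ for $\tau\ge1$, and \eqref{blowdown} applies. However, $\|h_j-a\Ric_j\|_1\ge1$ for every $a$, by the definition of $e(s_j)$. This is a contradiction.

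Thus $e(s)=0$ for all large $s$. By Lemma~\ref{tight}(i), $h=a(s)\Ric$ on $[-s,0)$. In particular, $a(s)$ is independent of $s$.
\end{proof}

\section{Convex solutions of the heat equation}\label{convex section}

In this section we prove Theorems~\ref{main} and~\ref{four}. We need a nontrivial solution to which Proposition~\ref{liouville} can be applied, and this is where noncompactness is used.

\begin{proposition}\label{convex}
Suppose $M$ is noncompact, $(M,g(0))$ contains no line, and some asymptotic shrinker is a product $\R^k\times N$ with $N$ compact. Then there is a nonconstant solution of $\Box u=0$ on $M\times(-\infty,0]$ such that
\[\nabla^2u\ge0,\qquad|\nabla u|\le(1+\tau+\bar L)^{1/4}.\]
\end{proposition}

Let $g_j(t)=\tau_j^{-1}g(\tau_jt)$ converge to $\R^k\times N$. We use the embeddings in the definition of smooth convergence to identify larger and larger subsets of $\R^k\times N$ with subsets of $M$. Fix a point $o\in N$, and let $x_j(y)\in M$ correspond to $(y,o)$.

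Take a ray in $(M,g_j(-1))$ starting at $x_j(0)$, and let $b_j$ be its Busemann function. We choose the sign so that $b_j$ is convex, and normalise so that $b_j(x_j(0))=0$. Let $u_j$ be the Lipschitz solution of the heat equation on $(M,g_j(t))$, $t\in[-1,0]$, with initial data $b_j$. Then $|\nabla u_j|\le1$. Since the sectional curvature is bounded and nonnegative, $u_j$ remains convex \cite[Section~2]{Ni}. In particular,
\begin{equation}\label{increasing}
\partial_tu_j=\Delta u_j\ge0.
\end{equation}

After passing to a subsequence, $b_j$ converges to a convex function $\bar b$ on $\R^k\times N$. It depends only on $y$, because $N$ is compact. It is nonconstant, because it has slope one along a ray. For $t<0$, the functions $u_j$ converge locally to the Lipschitz solution $\bar u(y,t)$ of the Euclidean heat equation with $\bar u(\cdot,-1)=\bar b$. This solution extends to $t=0$, and we put $B=\bar u(\cdot,0)$. The function $B$ is convex and 1-Lipschitz, and $0\le B-\bar u(\cdot,-\varepsilon)\le C\sqrt\varepsilon$.

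\begin{lemma}\label{slope}
Under the assumptions of Proposition~\ref{convex}, $\nabla B(0)\ne0$.
\end{lemma}

\begin{proof}
Suppose $\nabla B(0)=0$. We will find a line in $(M,g(0))$. The Hessian of $B$ is the convolution of $\nabla^2\bar b\ge0$ with a Gaussian, so its null space does not depend on $y$. Let $V$ be the orthogonal complement of this null space, and let $\pi$ be the projection onto $V$. Then $B=B\circ\pi$ and $V\ne0$, and $B|_V$ is strictly convex with its minimum at the origin. So
\[\Omega=\{y\in V:B(y)\le B(0)+1\}\]
is a compact convex neighbourhood of the origin in $V$.

Choose radii $r_j\to\infty$ sufficiently slowly. Choose 1-Lipschitz maps $\R^k\to V$ which equal $\pi$ for $|y|\le r_j$ and vanish for $|y|\ge2r_j$. Regard them as maps on $M$, extended by zero, and evolve them by the heat equation from time $-1$. This gives maps $U_j:M\times[-1,0]\to V$. Applying the gradient estimate to each component in each direction, we see that $U_j(\cdot,t)$ is $(1+o(1))$-Lipschitz for $g_j(t)$. Also $U_j\to\pi(y)$ locally uniformly for $t<0$.

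We claim that, uniformly for $y\in\Omega$ and $t\in[-1,0]$,
\begin{equation}\label{homotopy}
B\big(U_j(x_j(y),t)\big)\ge B(y)-o(1).
\end{equation}
Fix $\varepsilon\in(0,1)$. For $t\le-\varepsilon$ the claim follows from the convergence of $U_j$. For $t>-\varepsilon$, write $x=x_j(y)$ and $\nu=\nu_{x,t;-\varepsilon}$. By \eqref{moment} and \eqref{static}, $\int\bar L(\cdot,\varepsilon)\,d\nu\le C$. At time $-\varepsilon$, the functions $u_j$ and $U_j$ are bounded by a multiple of $1+\bar L^{1/2}$, so they are uniformly integrable. Their local convergence therefore gives
\[u_j(x,t)=\int u_j(\cdot,-\varepsilon)\,d\nu\le\int B\big(U_j(\cdot,-\varepsilon)\big)\,d\nu+o(1).\]
Since $\Box U_j=0$ and $\Box|U_j|^2=-2|\nabla U_j|^2\ge-4k$, we have
\[\int|U_j(\cdot,-\varepsilon)-U_j(x,t)|^2\,d\nu\le4k\varepsilon.\]
Together with \eqref{increasing}, these estimates yield
\[B(y)-C\sqrt\varepsilon-o(1)\le u_j(x,-\varepsilon)\le u_j(x,t)\le B\big(U_j(x,t)\big)+C\sqrt\varepsilon+o(1).\]
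As $\varepsilon$ is arbitrary, \eqref{homotopy} follows.

Define $W_j:\Omega\to V$ by $W_j(y)=U_j(x_j(y),0)$. Because $g_j(0)\le g_j(-1)$, a subsequence converges uniformly to a 1-Lipschitz map $W$. The maps $y\mapsto U_j(x_j(y),t)$ form a homotopy from the identity to $W_j$. If $w$ is an interior point of $\Omega$ and $j$ is large, then by \eqref{homotopy} this homotopy avoids $w$ on $\partial\Omega$. By invariance of the degree, $w\in W_j(\Omega)$. Hence $W(\Omega)\supset\Omega$.

Composing $W$ with the nearest point projection onto $\Omega$, we obtain a 1-Lipschitz surjection of a compact metric space onto itself. Such a map is an isometry. So $|W(y)-W(-y)|\ge2|y|$ whenever $\pm y\in\Omega$. Fix such a $y\ne0$. Then
\[d_{g_j(0)}\big(x_j(y),x_j(-y)\big)\ge2|y|-o(1).\]
On the other hand, $d_{g_j(0)}(p,x_j(0))^2\le\bar L(x_j(0),\varepsilon)\le C\varepsilon+o(1)$ for every $\varepsilon>0$. Thus
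\[d_{g_j(0)}\big(p,x_j(\pm y)\big)\le|y|+o(1).\]
In $(M,g(0))$, the points $x_j(\pm y)$ therefore escape to infinity, and their comparison angle at $p$ tends to $\pi$. Minimising segments from $p$ to these points subconverge to two rays. By Toponogov's monotonicity of comparison angles, the rays form a line.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{convex}]
Undo the scaling by setting $w_j(x,t)=\tau_j^{1/2}u_j(x,t/\tau_j)$. This is a convex solution of the heat equation on $(M,g(t))$, $t\in[-\tau_j,0]$, with $|\nabla w_j|\le1$. Put
\[Q=1+\tau+\bar L,\qquad A_j=\sup_{M\times(-\tau_j,0)}Q^{-1/4}|\nabla w_j|.\]
Let $\varepsilon>0$ be small and $j$ large. At $(x_j(0),-\varepsilon\tau_j)$ we have $Q\le C\varepsilon\tau_j$, and Lemma~\ref{slope} gives $|\nabla w_j|\ge c$, with $c$ and $C$ independent of $\varepsilon$. Hence $\tau_j^{1/4}A_j\to\infty$. Choose points $(p_j,t_j)$ at which $Q^{-1/4}|\nabla w_j|\ge A_j/2$, and let $Q_j$ be the value of $Q$ there. Then $Q_j\le(2/A_j)^4=o(\tau_j)$.

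We claim that $Q_j$ is bounded. If not, pass to a subsequence with $Q_j\to\infty$ and rescale the flow by $Q_j^{-1}$. On the rescaled flows, the functions $v_j=A_j^{-1}Q_j^{-3/4}w_j$ satisfy
\[|\nabla v_j|\le(Q_j^{-1}+\tau+\bar L)^{1/4},\]
and $|\nabla v_j|\ge1/2$ at a point where $\tau+\bar L\le1$. After subtracting constants, they subconverge to an ancient convex solution $v$ on an asymptotic shrinker. The lift of $v$ to the universal cover depends only on $(y,t)$, and $|\nabla v|\le C(\tau+|y|^2)^{1/4}$. By the Liouville theorem for the Euclidean heat equation, $\nabla v$ is constant. Letting $(y,\tau)\to0$ shows that $\nabla v=0$. But $|\nabla v_j|$ is a subsolution of the heat equation, so
\[\frac12\le\int|\nabla v_j|(\cdot,-2)\,d\nu_{p_j,t_j/Q_j;-2}.\]
The integrand tends to zero locally, and is uniformly integrable by \eqref{moment}. This is a contradiction.

So the points $(p_j,t_j)$ stay in a compact subset of $M\times(-\infty,0]$. After subtracting constants, the functions $w_j/A_j$ subconverge smoothly on $M\times(-\infty,0]$. The limit $u$ has the required properties.
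\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
If $(M,g(0))$ contains a line, then it splits off a factor $\R$ by Toponogov's splitting theorem. By Lemma~\ref{facts}(d), the whole flow splits. The other factor satisfies the hypotheses of the theorem, with asymptotic shrinker $\R^{k-1}\times N$. Repeating this, we may assume that $(M,g(0))$ contains no line. We may also assume that $M$ is noncompact.

Let $u$ be given by Proposition~\ref{convex}, and set $h=\nabla^2u\ge0$. Consider the backward parabolic ball of radius $c(\tau/(1+\ell))^{1/2}$ about a given point. By Lemma~\ref{facts}(b), the quantities $\tau$ and $1+\ell$ vary by bounded factors on it, and the curvature is at most $C(1+\ell)/\tau$. Interior estimates give
\[|h|\le C(1+\tau+\bar L)^{1/4}\Big(\frac{1+\ell}\tau\Big)^{1/2}.\]
Hence $h$ is a solution in the sense of Section~\ref{liouville section}, and $\|h\|_\tau\le C\tau^{-1/4}$ for $\tau\ge1$. By Proposition~\ref{liouville}, $\nabla^2u=a\Ric$ for a constant $a\geq0$.

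If $a=0$, then $\nabla u$ is a nonzero parallel gradient field, and $(M,g(0))$ contains a line. So $a>0$, and $\Ric=\nabla^2(u/a)$. That is, $(M,g(t))$ is a steady gradient soliton.
\end{proof}

To deal with dimension four we use Ni's splitting theorem \cite[Theorem~2.3]{Ni}, which we state for ancient solutions.

\begin{theorem}[Ni]\label{Ni}
A complete, simply connected ancient Ricci flow with bounded nonnegative sectional curvature splits as $K\times M_1$. Here $K$ is compact, $M_1$ is diffeomorphic to a Euclidean space, and $M_1$ carries a strictly convex exhaustion function at each time.
\end{theorem}

The factor $K$ is the product of the compact de Rham factors, so it does not depend on time.

\begin{proof}[Proof of Theorem~\ref{four}]
Write $M=K\times M_1$ as in Theorem~\ref{Ni}. If $K$ is not a point, then $\dim M_1\le2$. There is no noncompact ancient $\kappa$-solution of dimension 2 \cite[Section~11.3]{Perelman}, so $M_1$ is flat by Lemma~\ref{factor}, and we are done.

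Suppose then that $M$ is diffeomorphic to $\R^4$. An asymptotic shrinker $\bar M$ has the form $(\R\times\Sph^3)/\Gamma$ or $(\R^2\times\Sph^2)/\Gamma$, and its compact subsets embed in $\R^4$. By Theorem~\ref{main}, it suffices to show that $\Gamma$ acts trivially on the Euclidean factor.

In the first case, a nontrivial action would make $(\{0\}\times\Sph^3)/\Gamma$ a one-sided closed hypersurface in $\R^4$, which is impossible. In the second case $\Gamma$ acts freely on $\{0\}\times\Sph^2$. If it is nontrivial, it is generated by the antipodal map together with an orthogonal involution of $\R^2$. Since $\bar M$ is orientable, this involution is a reflection, and so it fixes a nonzero vector. We obtain an embedding of $\mathbb{RP}^2$ in $\R^4$ with a nowhere vanishing normal field. This is impossible, since the normal Euler number of such an embedding is $\pm2$ by the Whitney--Massey theorem \cite{Massey}.
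\end{proof}

\section{Type~I solutions without noncollapsing}\label{type I section}

It remains to prove Theorem~\ref{collapsed}. We use the following result of Cheng and Zhang: a complete Type~I ancient solution with bounded curvature and $\inj(g(t))\ge c\sqrt{-t}$ is $\kappa$-noncollapsed for some $\kappa>0$. This is what is proved in \cite[Sections~3 and~4]{Cheng-Zhang}, where positive curvature is assumed only in order to obtain the injectivity radius bound. We get that bound from Theorem~\ref{Ni} instead, by a classical argument of Klingenberg and Gromoll--Meyer.

\begin{proof}[Proof of Theorem~\ref{collapsed}]
Write $M=K\times M_1$ as in Theorem~\ref{Ni}. Fix $t<0$. Let $f$ be a strictly convex exhaustion function on $M_1$ at time $t$, and let $S\le C/(-t)$ be a positive upper bound for the sectional curvature. We claim that $\inj(M_1)\ge\pi/\sqrt S$.

Suppose this fails at a point $x$, and let $x_0$ minimise the injectivity radius on the compact set $\{f\le f(x)\}$. By Klingenberg's lemma there is a geodesic loop at $x_0$ of length $2\inj(x_0)$. By convexity, the loop stays in $\{f\le f(x)\}$. Its midpoint has $x_0$ as a cut point at distance $\inj(x_0)$, so by minimality $x_0$ is a nearest cut point of the midpoint. Applying Klingenberg's lemma again, we find that the loop is smooth at $x_0$. But a strictly convex function rules out closed geodesics. This proves the claim.

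Consequently $M_1$ is $\kappa$-noncollapsed. If it were nonflat, then by \cite[Theorem~1.1]{LRA} it would have a compact factor of dimension at least 2, which is impossible since $M_1$ is contractible. So $M_1=\R^m$. We have $m\ge1$ because $M$ is noncompact, and $m\le n-2$ because $M$ is nonflat.
\end{proof}

\end{document}
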